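\documentclass[12pt, reqno, letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amssymb, amsmath, amsthm, hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{THM}{Theorem}[section]
\newtheorem{PROP}[THM]{Proposition}
\newtheorem*{THMA}{Theorem A}
\newtheorem*{THMB}{Theorem B}
\newtheorem*{THMC}{Theorem C}
\theoremstyle{definition}
\newtheorem{DEF}[THM]{Definition}
\newtheorem{RMK}[THM]{Remark}

\newcommand{\bb}{\mathbb}
\newcommand{\A}{\mathbb A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\tP}{\widetilde P}
\newcommand{\msh}{\mu\mathrm{sh}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\ms}{SS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
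\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\title{Floer homotopy theory without truncation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an untruncated, Hamiltonian invariant Floer homotopy type for every rational pair of closed Lagrangians in a closed symplectic manifold. Its coefficient ring is the quotient of a Thom spectrum by a single element, and is universal: Floer theories over a ring spectrum $R$ are the same as maps from this ring to $R$. The construction uses sheaves on the space of Hamiltonians, and no holomorphic curves. For monotone Lagrangians of minimal Maslov number $N\ge3$, we show that it recovers filtered Floer homology, and that every functorial spectral lift of the Floer complex is a base change of it. Over $\tau_{\le N-3}MU$, each $U$-brane has a unique Floer theory. We show on $\bb{RP}^n\subset\bb{CP}^n$ that existence can fail at the next Postnikov stage.
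\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Cohen, Jones and Segal \cite{CJS} proposed to build a stable homotopy type out of the moduli spaces of Floer trajectories of all dimensions. For exact Lagrangians this has been carried out, cf.~Large \cite{Large} and Porcelli--Smith \cite{PS}. In the presence of bubbling, there is Hamiltonian theory over Morava $K$-theory and over $\bb Z$ \cite{AB,BX}, and chain-level Lagrangian theory with bounding cochains \cite{FOOO,Rab}. For a monotone Lagrangian of minimal Maslov number $N$, Bonciocat \cite{Bon} keeps only the moduli spaces that are too small to contain a disk bubble, and obtains a module over the Postnikov truncation $\tau_{\le N-3}MU$. This raises the question of what exists beyond the truncation, and over which ring. The Hamiltonian invariance of the resulting pro-spectrum is also left open in \cite{Bon}.

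We approach these questions by treating all Hamiltonians at once. Let $L_0,L_1$ be closed Lagrangians in a closed symplectic manifold $(M,\omega)$, and let $P$ be a component of the space of smooth paths from $L_0$ to $L_1$. We call these data \emph{rational} if the closed form $v\mapsto\int\omega(\dot x,v)\,dt$ on $P$ has period group $a\bb Z$ with $a>0$. Let $\tP\to P$ be the associated infinite cyclic cover, and $N$ the Maslov index of some loop of period $a$. The data are \emph{monotone} if the Maslov class on $\pi_1P$ is a positive multiple of the period class. When $L_0=L_1=L$ is connected and $P$ contains the constant paths, these are the usual conditions on $\pi_2(M,L)$. The diagonal in $M\times\overline M$ gives Hamiltonian theory.

Put $\cH=C^\infty([0,1]\times M)$. A chord $x$ of $H\in\cH$ defines the covector $K\mapsto\int K(t,x(t))\,dt$ at $H$, and the chords of action zero sweep out a Legendrian $\Lambda$ over $\cH$. We think of a Floer homotopy type as assigning to $H$ the negative sublevel set of its action functional. This suggests the following definition, made precise in {\sc Def.~\ref{def:theory}}. A \emph{Floer theory over} an $\bb E_1$-ring spectrum $R$ is a sheaf of $R$-modules on $\cH$, taken modulo constant sheaves, which has microsupport in $\Lambda$ and gains one free cell when the action of a non-degenerate chord crosses zero.

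Let $\A_0$ be the Thom ring spectrum of $\Omega\tP\to\Omega(U/O)\simeq\bb Z\times BO$, the looping of the polarization map. It is the coefficient ring one would expect if there were no bubbles.

\begin{THMA}
For any rational data there is a map of $\bb E_1$-ring spectra $\A_0\to\A$ and a Floer theory $X$ over $\A$, with the following properties.
\begin{enumerate}
\item There is a cofiber sequence of $\A_0$-modules
\[ \Sigma^{N-2}\A_0\overset{w}\longrightarrow\A_0\longrightarrow\A. \]
If $L_0=L_1$ is connected and $P$ contains the constant paths, then $\A\ne0$.
\item For non-degenerate $H$, the associated $\A$-module $X^{[s,t)}(H)$ has one free cell for each capped chord of action in $[s,t)$. The pro-module $\{X^{[s,\infty)}(H)\}_{s\to-\infty}$ is canonically independent of $H$.
\item For every $\bb E_1$-ring spectrum $R$, base change of $X$ identifies the space of ring maps $\A\to R$ with the space of based Floer theories over $R$.
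\end{enumerate}
\end{THMA}

Thus the price of bubbling is a single relation $w$, rather than all homotopy groups above degree $N-3$. We call a ring map $\A_0\to R$ an \emph{$R$-brane}. {\sc Thm.~\ref{thm:obs}} gives a complete sequence of obstructions to extending a brane to a Floer theory, over any $R$, including the sphere spectrum. In the monotone case, we can compare with holomorphic curves.

\begin{THMB}
Assume the data are monotone, with $N\ge3$.
\begin{enumerate}
\item The rings are connective, and $\tau_{\le N-3}\A_0\simeq\tau_{\le N-3}\A$. Hence a $U$-brane in the sense of \cite{Bon} determines a Floer theory over $\tau_{\le N-3}MU$, uniquely up to contractible choice.
\item For non-degenerate $H$, the homotopy groups of $H\bb F_2\otimes_\A X^{[s,t)}(H)$ are the filtered Floer homology groups ${\rm HF}^{[s,t)}_*(H;\bb F_2)$.
\item Every lift of the filtered Floer complexes to modules over a connective ring spectrum, functorial under continuation as in {\sc Def.~\ref{def:lift}}, is a base change of $X$.
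\end{enumerate}
\end{THMB}

\begin{THMC}
Let $n\equiv3\pmod4$ and $L_0=L_1=\bb{RP}^n\subset\bb{CP}^n$, so that $N=n+1$. Infinitely many $U$-branes admit no Floer theory over $\tau_{\le N-2}MU$. In particular $w\neq0$ here, and the level $N-3$ in {\sc Thm.~B} is optimal.
\end{THMC}

It is suggested in \cite{Bon}, following Abouzaid, that the truncation level might be doubled. For Floer theories in our sense, {\sc Thm.~C} shows that this needs a condition on the brane. Two comparisons are not made here. We do not identify $w$ with a bordism class of holomorphic disks, though we expect this. Nor do we identify our truncated module with the one in \cite{Bon}: to apply {\sc Thm.~B}(3) to that construction, one would first have to equip it with coherent continuation maps.

Our tools come from the microlocal theory of sheaves \cite{KS,GKS}, brought into symplectic topology by Tamarkin, who also constructed a microlocal category for closed symplectic manifolds \cite{Tam}. The doubling construction is due to Guillermou \cite{Gui}; see \cite{JT,NS} for spectra and \cite{Li} for non-compact Legendrians. For non-exact Lagrangians in cotangent bundles, it was developed by Asano--Ike \cite{AI} in the rational case and by Ike--Kuwagaki \cite{IK}, who define sheaf-theoretic bounding cochains. Our formula for $\A$ is modelled on the twist of a swappable stop, studied by Sylvan \cite{Syl} and Kuo--Li \cite{KL}. It also echoes the relation between augmentations and superpotentials found by Dimitroglou Rizell--Golovko \cite{DG}. The new ingredient is the estimate of {\sc Prop.~\ref{prop:sep}}, which makes these methods work over the infinite-dimensional space $\cH$, and thereby on an arbitrary closed $M$.

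\subsection*{Outline}
\begin{enumerate}
\item In {\sc\S\ref{ssec:leg}} we prove the estimate and show that $\Lambda\simeq\tP$. Sheaves on $\cH$ and Floer theories are defined in {\sc\S\ref{ssec:sh}}.
\item In {\sc\S\ref{ssec:double}} we construct very short action windows, and in {\sc\S\ref{ssec:prop}} we stretch them to a full period. We deduce {\sc Thm.~A} and the obstruction theory in {\sc\S\ref{ssec:ring}}.
\item {\sc Thm.~B} is proved in {\sc\S\S\ref{ssec:trunc}--\ref{ssec:hf}}, and {\sc Thm.~C} in {\sc\S\ref{ssec:proj}}. Holomorphic curves occur only in {\sc\S\ref{ssec:hf}}.
\end{enumerate}

\section{General construction}

\subsection{The Legendrian of chords}\label{ssec:leg}
Fix a primitive $\alpha:P\to\bb R/a\bb Z$ of the form above, and write $\tP=\{(x,c)\in P\times\bb R:c\equiv\alpha(x)\}$. For $H,K\in\cH$ put
\[ \xi_x(K)=\int_0^1K(t,x(t))\,dt,\qquad \cS_H(x,c)=c+\xi_x(H). \]
The action $\cS_H$ descends to a function $P\to\bb R/a\bb Z$. Its critical points are the \emph{chords}, i.e.~the paths in $P$ with $\dot x=X_H(x)$, where $\omega(-,X_H)=dH$. Their lifts to $\tP$ are the \emph{capped chords}. The index is the relative Morse index of $\cS_H$, defined by spectral flow. Along a loop in $P$ it changes by the Maslov index.

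Give $\cH$ the norm $\|H\|=\max_t\|H_t\|_{C^2}$, normalized so that $|H|\le\|H\|$ and $\|1\|=1$. Fix an embedding $f=(f_i):M\to\bb R^k$. Let $\cH_n\subset\cH$ be spanned by $1$ and the functions $t^jf_i$ with $j\le n$. For a subspace $V\subset\cH$, write $\|\cdot\|_V$ for the dual norm on $V^*$.

\begin{PROP}[Separation of chords]\label{prop:sep}
There are a constant $C$ and a non-decreasing function $n(\rho)$ such that the following holds whenever $V\supset\cH_{n(\rho)}$ and $\|H\|<\rho$. Let $x,y$ be trajectories of $X_H$, and $e=\|\xi_x-\xi_y\|_V$.
\begin{enumerate}
\item One has $\max_t|f(x(t))-f(y(t))|\le C(1+\|H\|)e$. If $\zeta\neq0$ solves the linearized flow equation along $x$, then $K\mapsto\int dK(\zeta)\,dt$ is nonzero on $V$.
\item If $x,y\in P$, and $\cS_H(y)-\cS_H(x)\equiv u$ with $0\le u\le a$, then
\[ \sqrt{u(a-u)}\le C(1+\|H\|)\,e. \]
\end{enumerate}
\end{PROP}

\begin{proof}
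Put $z=f(x)-f(y)$, $\delta=\max|z|$ and $I=\int|z|^2dt$. We have $|\dot z|\le\ell|z|$, where $\ell=C_1(1+\|H\|)\ge1$. So $z$ is $\ell\delta$-Lipschitz, and $|z|\ge\delta/2$ on an interval of length $1/(2\ell)$. Hence $I\ge\delta^2/(8\ell)$.

The $n$-th Bernstein polynomial $b$ of $z$ satisfies $|b|\le\delta$ and $|b-z|\le\ell\delta/\sqrt n$. Choose $n(\rho)$ so that the last bound is at most $\delta/(16\ell)$. The Hamiltonian $K=\langle b(t),f\rangle$ lies in $V$ and has norm at most $C_2\delta$. Therefore
\[ C_2\delta e\ge(\xi_x-\xi_y)(K)=\int\langle b,z\rangle\,dt\ge I-\frac{\delta^2}{16\ell}\ge\frac I2. \]
It follows that
\begin{equation}\label{eq:sep}
\delta\le16C_2\ell e,\qquad I\le32C_2^2\ell e^2.
\end{equation}
This is the first half of (1). The same argument with $z=df(\zeta)$ gives the second.

For (2), fix a small $\delta_0>0$ depending only on the geometry. If $\delta\ge\delta_0$, then \eqref{eq:sep} bounds $\ell e$ from below, which suffices. Otherwise join $x(t)$ to $y(t)$ by short geodesics $s\mapsto x_s(t)$, using metrics $g_t$ such that $L_i$ is totally geodesic for $g_i$. Then $x_s\in P$ and $|\partial_sx_s|\le C_3|z|$. Since $x,y$ are trajectories, $\dot x_s-X_H(x_s)$ is a function of $(s,t,x(t),y(t))$. It vanishes when $x(t)=y(t)$ and is $O(\ell)$-Lipschitz in these two variables, so its norm is at most $C_3\ell|z|$. Integrating
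\[ \partial_s\cS_H(x_s)=\int\omega(\dot x_s-X_H(x_s),\partial_sx_s)\,dt \]
gives ${\rm dist}(u,a\bb Z)\le C_4\ell I$. Now use \eqref{eq:sep} and $u(a-u)\le a\cdot{\rm dist}(u,a\bb Z)$.
\end{proof}

The exponents in (2) matter. In {\sc\S\ref{ssec:prop}} we use that $\int_0^a du/\sqrt{u(a-u)}$ converges, while $\int_0^\infty d\rho/(1+\rho)$ diverges.

\begin{DEF}[Charts]
A \emph{chart} is a ball $B=\{H\in V:\|H\|<\rho\}$ in a finite-dimensional subspace $V\supset\cH_{n(\rho)}$ of $\cH$. Charts are directed by inclusion, and exhaust $\cH$. Put
\[ \Lambda_B=\{(H,[\xi_x|_V]):x\text{ is a chord of }H,\ \cS_H(x)=0\in\bb R/a\bb Z\}\subset S^*B. \]
We write $\pi:\Lambda_B\to B$ for the projection, and $\tau(\xi)=\xi(1)$. Note that $\tau(\xi_x)=1$.
\end{DEF}

The \emph{polarization map} $P\to U/O$ sends $x$ to the difference of $T_{x(0)}L_0$ and $T_{x(1)}L_1$, compared by transport along $x$. We choose its sign so that the next statement holds.

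\begin{PROP}[Topology of $\Lambda$]\label{prop:top}
Each $\Lambda_B$ is a properly embedded Legendrian submanifold. The maps $(H,x)\mapsto(x,-\xi_x(H))$ induce a weak equivalence $\operatorname{hocolim}_B\Lambda_B\simeq\tP$. The stable Gauss map of $\Lambda_B$ is the pull-back of the polarization map.
\end{PROP}

\begin{proof}
Let $Z$ be the space of pairs $(H,x)$ with $H\in B$ and $x$ a chord. By {\sc Prop.~\ref{prop:sep}}(1), variations of $H$ within $V$ move the endpoint of a trajectory in all directions, so $Z$ is a manifold. The same statement shows that $(H,x)\mapsto(H,\xi_x)$ embeds $Z$ in $T^*B$, properly over $B$. On $Z$ one has $d(\cS_H(x))=\xi_x(dH)$, and this form is nonzero in the direction of the constants. The first claim follows.

For the second, take a smooth family in $\tP$ parametrized by a disk, lifted to some $\Lambda_B$ near the boundary. We deform it, relative to the boundary, to a family that lifts. Being a chord of action zero is a solvable affine condition on the Hamiltonian. So the paths $x_\sigma$ of our family are such chords for a smooth family $H_\sigma\in\cH$ extending the given one. Using a partition of unity in $\sigma$, approximate $H_\sigma$ by a family in a finite-dimensional subspace, without changing it near the boundary. By the implicit function theorem, a small correction in $\cH_n$, with $n$ large, makes the trajectory from $x_\sigma(0)$ end at $x_\sigma(1)$ again. A small constant restores the action. The new chords are close to the old ones and have the same endpoints, as required.

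For the last claim, identify the tangent spaces along $x$ with $E=T_{x(0)}M$ by the linearized flow. Let $b:V\to E$ be the surjection $b(K)=\int X_K\,dt$. A tangent vector to $Z$ is a triple $(K,v_0,v_1)$ with $v_i\in TL_i$ and $v_1-v_0=b(K)$. The corresponding variation of $\xi_x$ is
\[ \tfrac12\omega(v_0+v_1,b(-))+\beta(K,-), \]
where $\beta$ is the symmetric part of $\iint_{t'<t}\omega(X_K(t'),X_{K'}(t))$. Deform $\beta$ to zero and split off $\ker b$. What remains is $TL_0\times TL_1\subset\overline E\times E\cong T^*E$, with the diagonal as vertical subspace. This represents the polarization map.
\end{proof}

\subsection{Sheaves on the space of Hamiltonians}\label{ssec:sh}
All categories are $\infty$-categories, sheaves take values in spectra, and $\Hom$ is the mapping spectrum. We regard $\ms(F)$ as a subset of the cosphere bundle, with the convention that the constant sheaf on $\{G<0\}$, extended by zero, has microsupport $[dG]$. For a submersion $p$, the left adjoint of $p^*$ is written $p_\sharp$. Besides the usual bounds for microsupports under colimits, non-characteristic pull-back and proper push-forward, we use the following results. See \cite{RS,JT,NS,KL} for the theory with spectral coefficients.
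\begin{enumerate}
\item[(S1)] Let $F$ be a sheaf on a vector space whose microsupport is non-negative on a closed convex cone $\gamma$. Then $F$ is pulled back from the cone topology \cite[5.2.3]{KS}. For $K\in\gamma$ one has $\Gamma_c([H-K,H),F)=0$, and there are functorial maps $F\to T_KF$, where $(T_KF)_H=F_{H-K}$. This applies locally as well, along segments.
\item[(S2)] Let $F$ be a germ at $p$, let $\Gamma$ be a proper closed convex cone of covectors at $p$, and let $W$ be a neighborhood of $\Gamma\cap\ms(F)$. There is a map of germs $F'\to F$ which is a microlocal isomorphism on the interior of $\Gamma$, with $\ms(F')_p\subset W$ \cite[6.1.4]{KS}.
\item[(S3)] On a smooth Legendrian, the stack $\msh$ of microsheaves is locally constant, with stalk the category of spectra. It is classified by the stable Gauss map followed by $BJ:U/O\to B{\rm Pic}(\bb S)$ \cite{Jin}. Simple sheaves, i.e.~those whose microstalk is a sphere, remain simple under transverse restriction and push-forward \cite[\S7.5]{KS}. Morphisms of microsheaves are given by $\mu hom$, which sits in Sato's triangle
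\[ \Delta^*\mathcal Hom(p_1^*F,p_2^*G)\to\mathcal Hom(F,G)\to\pi_*\mu hom(F,G), \]
where $\pi$ is the projection of the cosphere bundle \cite{Gui,KL}.
\item[(S4)] Let a contact isotopy of $S^*U$, parametrized by an open interval $I$, transport closed sets $Z_s$. Restriction to any slice is an equivalence from sheaves on $U\times I$ with microsupport in the movie of $Z_s$ to sheaves on $U$ with microsupport in $Z_s$. It is compatible with microlocalization and is given by a kernel \cite[\S3]{GKS}. The isotopy need not have compact support, but must exist for all times in $I$.
\end{enumerate}

Since $\tau>0$ on $\Lambda_B$, inclusions of charts are non-characteristic. We define
\[ \Sh_\Lambda(\cH)=\lim_B\Sh_{\Lambda_B}(B), \]
the limit along restriction of the categories of sheaves with microsupport in $\Lambda_B$. This category is stable and cocomplete, and colimits are computed on stalks.

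\begin{PROP}[Microlocalization]\label{prop:micro}
The stacks $\msh_{\Lambda_B}$ assemble to a local system of categories on $\tP$, classified by the polarization map followed by $BJ$. If $\cM$ is its category of sections, then microlocalization defines a functor $\mu:\Sh_\Lambda(\cH)\to\cM$, whose kernel consists of the constant sheaves.
\end{PROP}

\begin{proof}
We need a model of $\msh$ that is functorial in the chart. Take charts $B_0\subset B_1\subset B_2$, an open set $U\subset B_2$, and an open cone $O\subset V_1^*$. Say that a covector lies over $O$ if its restriction to $V_1$ does. Consider the sheaves on $U$ with microsupport in $\{\tau>0\}$ whose microsupport over $O$ is contained in $\Lambda_{B_2}$, modulo those with no microsupport over $O$. Sheafify in $(U,O)$ and restrict to $\Lambda_{B_0}$. The result is functorial for shrinking $B_2$ and for enlarging $B_1$, and it maps to $\msh_{\Lambda_{B_2}}|_{\Lambda_{B_0}}$.

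This last map is an equivalence. Indeed, by {\sc Prop.~\ref{prop:sep}}(1), a point $(H,\xi)$ of $\Lambda_{B_2}$ with $H\in B_0$ is determined by $H$ and $\xi|_{V_1}$. So (S2), applied to a small cone about $\xi$, replaces any representative of a microsheaf germ by one of the kind just considered. Moreover, such a representative vanishes in one stalk if and only if it vanishes in the other. Shrinking $B_2$ preserves simple sheaves, so it is an equivalence too. The poset of pairs $B_1\subset B_2$ above $B_0$ is contractible. We thus obtain compatible local systems on all $\Lambda_{B_0}$, and the functor $\mu$.

By (S3) and {\sc Prop.~\ref{prop:top}}, the classifying map is the asserted one on each finite connected subcomplex $Y$ of a countable CW model of $\tP$. The group $[Y,{\rm Pic}(\bb S)]$ is the product of a fixed copy of $\bb Z$ and a finite group. So there is no $\lim^1$ term, and the two maps agree on $\tP$. Finally, $\mu F=0$ means that $F$ is constant on every chart.
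\end{proof}

For $F\in\Sh_\Lambda(\cH)$, (S1) gives functorial \emph{continuation maps} $F_H\to F_{H'}$ whenever $H\ge H'$. The \emph{action windows} of $F$ are
\[ F^{[s,t)}(H)=\cofib(F_{H-s}\to F_{H-t}),\qquad F^{[s,\infty)}(H)=\colim_{t\to\infty}F^{[s,t)}(H). \]
They vanish for constant sheaves, and also when $[s,t)$ contains no critical value of $\cS_H$. We write $C_*(C;\nu)$ for the colimit of a local system of spectra $\nu$ on a space $C$. For $\nu$ of rank one, this is a Thom spectrum.

\begin{PROP}[Jumps]\label{prop:jump}
Suppose that the capped chords of $H$ of action $s$ form a Morse--Bott critical manifold $C$. There is an equivalence between microsheaves near $C$ and local systems of spectra on $C$ such that, if $\mu F$ corresponds to $\nu$, then
\[ F^{[s,s+\epsilon)}(H)\simeq C_*(C;\nu)\qquad\text{for small }\epsilon>0. \]
In particular, a non-degenerate chord $\lambda\in\Lambda$ defines a jump functor $j_\lambda$ from $\cM$ to spectra. Transport along a path from $\lambda$ to $\lambda'$, on which the index increases by $d$, gives $j_{\lambda'}\simeq\Sigma^dj_\lambda$. The same rule, with the Morse--Bott index, gives the degree of $\nu$.
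\end{PROP}

We prove this at the end of {\sc\S\ref{ssec:double}}. Fix a non-degenerate $H_0$ with exactly one capped chord of action zero. Let $\lambda_0\in\Lambda$ be this chord, give it index zero, and put $j=j_{\lambda_0}$.

\begin{DEF}[Floer theories and branes]\label{def:theory}
Let $\cC$ be the quotient of $\Sh_\Lambda(\cH)$ by the constant sheaves. A \emph{Floer theory over $R$} is a left $R$-module $F$ in $\cC$ such that $j\mu F\simeq R$. It is \emph{based} if such an equivalence of $R$-modules is given. An \emph{$R$-brane} is a left $R$-module $m$ in $\cM$, together with an equivalence $jm\simeq R$.
\end{DEF}

\subsection{Short windows by doubling}\label{ssec:double}
We add the length $u\in(0,a)$ of a window as a variable, and put $q(H,u)=H$, $r(H,u)=H-u$. Pulling back $\Lambda$ gives two disjoint Legendrians over $B\times(0,a)$:
\[ \Lambda_q=\{(H,u;\xi_x,0):\cS_H(x)=0\},\qquad \Lambda_r=\{(H,u;\xi_x,-1):\cS_H(x)=u\}, \]
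where $x$ ranges over the chords of $H$. For open $W\subset B\times(0,a)$, let $\cK(W)$ be the category of sheaves on $W$ with microsupport in $\Lambda_q\cup\Lambda_r$. For compact $Y\subset B\times[0,a)$, put
\[ \cK[Y]=\colim_{O\supset Y\text{ open}}\cK(O\cap\{u>0\}). \]
For compact $Q\subset B$, let $\cM[Q]$ be the category of germs of microsheaves along $\pi^{-1}(Q)$. Since $\Lambda_q$ and $\Lambda_r$ are interval bundles over $\Lambda$, microlocalization along them gives
\[ \mu_q,\mu_r:\cK[Q\times0]\to\cM[Q]. \]
These functors are natural in $(B,Q)$, by the construction in {\sc Prop.~\ref{prop:micro}}. The next result is a form of Guillermou's doubling \cite{Gui,KL}. We give a proof because $\pi$ is not finite.

\begin{PROP}[Doubling]\label{prop:double}
The functor $\mu_q$ has a left adjoint $D$, natural in $(B,Q)$. The unit ${\rm id}\to\mu_qD$ is an equivalence, and $\mu_rD\simeq\Sigma^{-1}$.
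\end{PROP}

\begin{proof}
Let $\cG$ be the stack on $B$ associated to $U\mapsto\Sh_\Lambda(U)/\{\text{local systems}\}$. For $F\in\Sh_\Lambda(U)$, convolution defines a sheaf $\Psi F$ near $U\times0$, with stalks
\[ (\Psi F)_{(H,u)}=\Gamma_c((H-u,H],F). \]
By (S1) there is a cofiber sequence $\Sigma^{-1}r^*F\to\Psi F\to q^*F$. So $\Psi F$ lies in $\cK$, and
\[ \mu_q\Psi\simeq\mu,\qquad\mu_r\Psi\simeq\Sigma^{-1}\mu. \]
The functor $\Psi$ kills local systems and commutes with restriction to smaller charts. It is therefore defined on $\cG$. We will show that
\begin{equation}\label{eq:local}
\mu:\cG\to\pi_*\msh_\Lambda\qquad\text{and}\qquad\mu_q:\Hom(\Psi F,E)\to\Hom(\mu F,\mu_qE)
\end{equation}
are equivalences, for all $F$ in $\cG$ and $E$ in $\cK$. Then $D=\Psi\mu^{-1}$ has the required properties. Both assertions can be checked on germs at a point $p\in B$.

\emph{Step 1: $\mu$ is fully faithful.} Let $O$ range over convex neighborhoods of $p$, with $e:O\to{\rm pt}$. The stalk of the first term in Sato's triangle is $\colim_O\Hom(e^*e_\sharp F,G)$, and $F\to e^*e_\sharp F$ is the universal map to a constant sheaf on $O$. So the stalk of the third term is
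\begin{equation}\label{eq:flat}
\colim_O\Hom_O\big(\fib(F\to e^*e_\sharp F),G\big),
\end{equation}
which is the mapping spectrum in $\cG_p$.

\emph{Step 2: each germ $E$ sits in a cofiber sequence $r^*F''\to E\to q^*F'$, where $F',F''$ have microsupport in $\Lambda$.} Write $V=V^\circ\times\bb R$, with coordinate $c$ along the constants, and put $c'=c-u$. Critical values of the action are nowhere dense, by Sard's theorem applied to local generating functions. So $p$ has arbitrarily small convex neighborhoods $O=O^\circ\times(c_-,c_+)$ such that $\pi(\Lambda)$ misses $\overline{O^\circ}\times\{c_-\}$. The sets
\[ W_O=O^\circ\times\{c_-<c'<c<c_+\} \]
form a basis of punctured neighborhoods of $(p,0)$. Take $O$ so small that $E$ is defined on a larger set of this kind, and let $F'$ be the restriction of $E$ to $\{c'=c_-\}$. The microsupport of $E$ is non-negative on $\partial_{c'}$, so (S1) gives a map $E\to q^*F'$ on $W_O$. This is an isomorphism near $c'=c_-$, where $\Lambda_r$ is absent. Microstalks are constant along $\Lambda_q$, so its fiber has microsupport in $\Lambda_r$ alone. The fiber is thus constant in $c$, and of the form $r^*F''$.

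\emph{Step 3: the second map in \eqref{eq:local} is an equivalence.} By Step 2 it suffices to treat $E=r^*G$ and $E=q^*G$. On $W_O$ we have $r_\sharp=\Sigma r_!$ and $q_\sharp=\Sigma q_!$. The stalk of $r_!\Psi F$ at $c'$ is the compactly supported cohomology of $\{(b,c):c'<b\le c<c_+\}$ with coefficients in $F_b$. It vanishes, as one sees by integrating first over $c\in[b,c_+)$. So for $E=r^*G$ both sides are zero. The same computation gives $(q_\sharp\Psi F)_c=\Gamma_c((c_-,c],F)$. Since $\Gamma_c([c,c_+),F)=0$, and $F$ is constant near $c=c_-$, this identifies $q_\sharp\Psi F$ with $\fib(F\to e^*e_\sharp F)$. The case $E=q^*G$ now follows from \eqref{eq:flat}.

\emph{Step 4: $\mu$ is essentially surjective.} Let $m$ be a microsheaf near $\pi^{-1}(p)$. If this fiber is finite, apply (S2) to a representative at each of its points, and take the direct sum. This represents $m$ by a germ with microsupport in $\Lambda$.

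In general, choose a closed ball $Q$ about $p$ such that $m$ is defined over a larger ball. Near $\pi^{-1}(p)$, the Legendrian $\Lambda\subset J^1V^\circ$ embeds in $T^*V^\circ$, by {\sc Prop.~\ref{prop:sep}}(1). A small compactly supported Hamiltonian isotopy of $T^*V^\circ$ lifts to a contact isotopy $\phi$ of $S^*V$ that commutes with translation by constants. Non-isolated critical points have infinite codimension, so for generic $\phi$ the Legendrian $\phi\Lambda$ is finite over a neighborhood of $Q$. Step 1 and the finite case apply to $\phi\Lambda$, and lift the transport of $m$ to a section of its stack $\cG$ over $Q$. Apply $\Psi$, restrict to a small fixed $u$, and transport back by (S4). Since $\phi$ is small, we obtain a sheaf near $p$ with microsupport in $\Lambda\cup T_u\Lambda$ and microlocalization $m$ along $\Lambda$. Choose $u$ with $p-u\notin\pi(\Lambda)$. Then the germ of this sheaf at $p$ has microsupport in $\Lambda$.
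\end{proof}

\begin{proof}[Proof of {\sc Prop.~\ref{prop:jump}}]
We may assume $s=0$. Lyapunov--Schmidt reduction of the action along $C$ gives a generating function $G$ for $\Lambda$ on $U\times C$, where $U$ is a neighborhood of $H$ in a chart. It satisfies $G(H+c,-)=c$. For a local system $\nu$ on $C$, put
\[ F_\nu={\rm pr}_{U\sharp}(\nu\otimes\bb S_{\{G<0\}})\in\Sh_\Lambda(U). \]
Distinct points of $C$ have distinct covectors, so $\nu\mapsto\mu F_\nu$ is local on $C$. It takes the constant sheaf to a simple microsheaf, and is therefore an equivalence of locally constant stacks. By \eqref{eq:local}, $F$ agrees near $H$ with $F_\nu$ modulo constant sheaves. The stalk of $F_\nu$ is zero at $H$, and is $C_*(C;\nu)$ at $H-\epsilon$. This gives the formula.

Near an arbitrary chord, the same reduction gives a local generating function, whose Morse index agrees with the index of the action up to a constant. By the Morse--Bott lemma, a critical manifold of index $i$ contributes to the associated simple microsheaf with a shift by $i$. Covering a path by such neighborhoods gives the remaining claims.
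\end{proof}

\subsection{Stretching a window to a full period}\label{ssec:prop}
Put $\cK(\cH)=\lim_B\cK(B\times(0,a))$. No single chart has enough room to stretch all its windows. The following result says that a larger chart always does.

\begin{PROP}[Propagation]\label{prop:prop}
Restriction $\cK(\cH)\to\lim_{(B,Q)}\cK[Q\times0]$ is an equivalence.
\end{PROP}

\begin{proof}
Fix $\kappa>0$ with $2a\kappa\le1$ and $16C\kappa\le1$. Call a smooth function $\theta:B\to(-\infty,\pi/2)$ \emph{slow} if $\{\theta\ge-1\}$ is compact and
\[ \|d\theta_H\|_V\le\frac{\kappa}{1+\|H\|}. \]
To it we attach the compact sets
\[ Q_\theta=\{\theta\ge0\},\qquad Y_\theta=\{(H,u):H\in Q_\theta,\ 0\le u\le a\sin^2\theta(H)\}. \]
The pairs $(B,Y_\theta)$ are cofinal among all pairs of a chart $B$ and a compact subset of $B\times[0,a)$. Indeed, $\int d\rho/(1+\rho)$ diverges, so in a sufficiently large chart a mollified function of $\|H\|$ can descend slowly from any value below $\pi/2$ to $-2$. It thus suffices to show that $\cK[Y_\theta]\to\cK[Q_\theta\times0]$ is an equivalence.

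For small $\delta>0$, put $\vartheta=\theta+\delta$, $U=\{\vartheta>0\}$ and $\psi_s=a\sin^2(s\vartheta)$. Consider
\[ W_{\delta,s}=\{(H,u):H\in U,\ 0<u<\psi_s(H)\},\qquad 0<s\le1. \]
The $W_{\delta,1}$ form a basis of punctured neighborhoods of $Y_\theta$, and the $W_{\delta,s}$ form one of $Q_\theta\times0$. So it is enough to show that $\cK(W_{\delta,1})\to\cK(W_{\delta,s})$ is an equivalence.

The map $(H,s)\mapsto(H,\psi_s(H))$ identifies $U\times(0,1)$ with $W_{\delta,1}$. Write $b=\sqrt{\psi_s(a-\psi_s)}$, a positive function on $U\times(0,1)$. Then
\[ \|d\psi_s\|_V\le\frac{2\kappa b}{1+\|H\|}\le\frac12,\qquad\partial_s\psi_s=2b\vartheta. \]
In these coordinates, $\Lambda_q$ is the movie of the constant Legendrian $\Lambda$, and $\Lambda_r$ is the movie of
\[ \Lambda_s=\{(H,[\xi_y-d\psi_s]):\cS_H(y)=\psi_s(H)\}. \]
By (S4), it remains to find a contact isotopy of $S^*U$, defined for all $s\in(0,1)$, which fixes $\Lambda$ and transports $\Lambda_s$.

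Normalize all covectors by $\tau=1$. The covector $\xi_y-d\psi_s$ then becomes one at distance at most $4\|d\psi_s\|_V$ from $\xi_y$. By {\sc Prop.~\ref{prop:sep}}(2), the fibers of $\Lambda$ and $\Lambda_s$ over $H$ are therefore at distance at least
\[ \frac{b}{C(1+\|H\|)}-\frac{8\kappa b}{1+\|H\|}\ \ge\ \frac{b}{2C(1+\rho)}. \]
Hence there is a smooth function $\chi_s(H,\xi)$ on $\{\tau=1\}$ with values in $[0,1]$, equal to $0$ near $\Lambda$ and to $1$ near $\Lambda_s$, with uniformly bounded support in $\xi$, and with $|\partial_\xi\chi_s|=O(1/b)$. One constructs it locally in $(H,s)$ and patches by a partition of unity in these variables. Define
\[ h_s(H,\xi)=\frac{\partial_s\psi_s}{1-d\psi_s(1)}\;\tau\;\chi_s(H,\xi/\tau) \]
for $\tau>0$, and extend by zero. This homogeneous Hamiltonian vanishes near $\Lambda$. Near $\Lambda_s$, it generates the lift of the motion along the constants which keeps $H-\psi_s(H)$ fixed. So its flow transports $\Lambda_s$.

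The velocity of this flow in the base is $|\partial_\xi h_s|=O(b\vartheta(1+1/b))=O(\vartheta)$. Since $\vartheta$ is Lipschitz, $\log\vartheta$ has bounded derivative along trajectories. They therefore stay over compact subsets of $U$, and the flow exists for all $s\in(0,1)$.
\end{proof}

Translation $T=T_a$ by the period preserves $\Lambda$, and so acts on $\Sh_\Lambda(\cH)$ and on $\cM$.

\begin{THM}[The left adjoint]\label{thm:adj}
The functor $\mu:\Sh_\Lambda(\cH)\to\cM$ has a left adjoint $\mu^L$. Its unit sits in a cofiber sequence of endofunctors of $\cM$,
\[ \Sigma^{-2}T\longrightarrow{\rm id}\longrightarrow\mu\mu^L. \]
\end{THM}

\begin{proof}
By {\sc Props.~\ref{prop:double}} and {\sc\ref{prop:prop}}, the functor $\mu_q:\cK(\cH)\to\cM$ has a left adjoint $D$, with $\mu_qD\simeq{\rm id}$ and $\mu_rD\simeq\Sigma^{-1}$. Consider
\[ \iota(H,u)=(H-u,a-u),\qquad\text{so that}\quad q\iota=r,\quad r\iota=q-a. \]
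It exchanges $\Lambda_q$ and $\Lambda_r$, and so induces an automorphism of $\cK(\cH)$, with $\mu_r\iota^*\simeq\mu_q$ and $\mu_q\iota^*\simeq T\mu_r$. Hence $D'=\iota^*D$ is left adjoint to $\mu_r$, with $\mu_rD'\simeq{\rm id}$ and $\mu_qD'\simeq\Sigma^{-1}T$. Using the counit, form
\begin{equation}\label{eq:E}
E=\cofib\big(\Sigma^{-1}D'\simeq D'\mu_rD\longrightarrow D\big).
\end{equation}
Then $\mu_rE=0$. So $E$ takes values in sheaves that are constant in $u$, and $E\simeq q^*\mu^L$ for a functor $\mu^L:\cM\to\Sh_\Lambda(\cH)$. As $q^*$ is fully faithful and $\mu_rq^*=0$, we get
\[ \Hom(\mu^Lm,F)\simeq\Hom(Em,q^*F)\simeq\Hom(Dm,q^*F)\simeq\Hom(m,\mu F). \]
Applying $\mu_q$ to \eqref{eq:E} gives the cofiber sequence.
\end{proof}

\subsection{The universal ring, and obstruction theory}\label{ssec:ring}
Let $g\in\cM$ be the object freely generated at $\lambda_0$, so that $\Hom(g,-)=j$. Since $\tP$ is connected, $g$ is a compact generator. By {\sc Prop.~\ref{prop:micro}}, its stalk at a point of $\tP$ is a Thom spectrum over the space of paths from $\lambda_0$ to that point, and $\End(g)$ is the Thom ring spectrum $\A_0$. (This fixes the conventions for the direction of loops.)

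\begin{DEF}[Universal Floer theory]
Put $X=\mu^Lg$ and $\A=\End(X)$. The functor $\mu^L$ induces the ring map $\A_0\to\A$.
\end{DEF}

\begin{proof}[Proof of {\sc Thm.~A}]
The sheaf $X$ is a left $\A$-module with $j\mu X\simeq\Hom(X,X)=\A$. So it is a based Floer theory over $\A$.

(3) By {\sc Prop.~\ref{prop:jump}}, the functor $\Hom(X,-)=j\mu$ is a cofiber of two stalks, so $X$ is compact. The kernel of this functor consists of the constant sheaves. Hence $\cC$ is equivalent to the localizing subcategory generated by $X$, and thus to the category of right $\A$-modules \cite[7.1.2.1]{HA}. Under this equivalence $j\mu$ is the forgetful functor. A based Floer theory over $R$ is then a right $\A$-action on the left $R$-module $R$, which is a ring map $\A\to R$. The corresponding sheaf is $R\otimes_\A X$. In the same way $R$-branes are ring maps $\A_0\to R$, and $\mu$ is restriction along $\A_0\to\A$.

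(2) The cell structure follows from {\sc Prop.~\ref{prop:jump}}. The continuation maps make $H'\mapsto X^{[0,\infty)}(H')$ an inverse system indexed by the directed set $(\cH,\le)$. For any $H$, the Hamiltonians $H-s$ with $s\to-\infty$ are cofinal in it. So all the pro-modules in question are canonically equivalent to this one.

(1) The object $Tg$ corepresents the jump at the translate of $\lambda_0$ by $a$. This translate is reached from $\lambda_0$ by lifting a loop in $P$ of period $-a$ and index $-N$. By {\sc Prop.~\ref{prop:jump}}, $Tg$ thus corepresents $\Sigma^{-N}j$, and so $Tg\simeq\Sigma^Ng$. To obtain the cofiber sequence, evaluate {\sc Thm.~\ref{thm:adj}} on $g$ and apply $j$.

Finally let $L_0=L_1=L$, and normalize $\alpha$ to vanish on the constant paths. Restrict \eqref{eq:E} to constant Hamiltonians $H=c$. Both $Dg$ and $D'g$ are constant on the triangle $0<c<u<a$. Near its vertex $(0,0)$, the formula for $\Psi$ and {\sc Prop.~\ref{prop:jump}} show that $Dg$ has stalk $\Sigma^{-1}C_*(L;\nu)$, where $\nu$ corresponds to $g$. Near $(a/2,a)$ the sheaf $D'g$ vanishes, since $-a/2\notin\pi(\Lambda)$. Hence $X_{a/2}\simeq\Sigma^{-1}C_*(L;\nu)$. This is a Thom spectrum over the homotopy fiber of $L\to\tP$, so it has nonzero mod $2$ homology. Thus $X\ne0$ and $\A\neq0$.
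\end{proof}

The $\A_0$-module $\A$ depends only on $w$. Its multiplication contains the higher obstructions, which play the role of those of Fukaya--Oh--Ohta--Ono \cite{FOOO}.

\begin{THM}[Obstructions]\label{thm:obs}
An $R$-brane $m$ has obstruction classes
\[ o_k\in\pi_{-2}\Hom_R(T^km,m),\qquad k\ge1, \]
each defined once null-homotopies of the previous ones are chosen. The brane extends to a Floer theory if and only if the choices can be made so that all $o_k$ vanish. If $R$ is commutative and $Tm\simeq\Sigma^Nm$, then $o_k\in R^{2-kN}(\tP)$.
\end{THM}

\begin{proof}
Work with $R$-modules throughout, and put $n_k=\Sigma^{-1}T^km$. We construct sheaves $F_k$ with cofiber sequences $m\to\mu F_k\to n_k$, and let $o_k$ be the connecting map. Start with $F_1=\mu^Lm$. A null-homotopy of $o_k$ is a splitting $n_k\to\mu F_k$. Let $F_{k+1}$ be the cofiber of its adjoint $\mu^Ln_k\to F_k$. Then
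\[ \cofib(m\to\mu F_{k+1})\simeq\cofib(\mu\mu^Ln_k\to n_k). \]
The map on the right is a retraction of the unit. By {\sc Thm.~\ref{thm:adj}}, its cofiber is $Tn_k=n_{k+1}$, and the induced map $n_k\to n_{k+1}$ is null. If the process continues forever, then $\mu(\colim F_k)\simeq m$.

Conversely, let $\mu F\simeq m$. By adjunction there is a map $F_1\to F$ under $m$. Any such map $F_k\to F$ gives a retraction $\mu F_k\to m$, whose fiber is a splitting. For this splitting the map extends to $F_{k+1}$, and we continue. For the last claim, $\Hom_R(m,m)$ is the spectrum of $R$-cochains on $\tP$.
\end{proof}

\section{Applications to monotone Lagrangians}

From now on the data are monotone and $N\ge3$.

\subsection{The truncated range}\label{ssec:trunc}
Following \cite{Bon}, a \emph{$U$-brane} is a lift of the polarization map $P\to U/O$ to $U$.

\begin{proof}[Proof of {\sc Thm.~B}(1)]
The Maslov class vanishes on $\tP$, so $\A_0$ is the Thom spectrum of a loop map $\Omega\tP\to BO$, and is connective. The fiber of $\A_0\to\A$ is $\Sigma^{N-2}\A_0$. Hence $\A$ is connective, and the map is an isomorphism on $\pi_i$ for $i\le N-3$. If $\pi_iR=0$ for $i>N-3$, the spaces of ring maps from $\A$ and from $\A_0$ to $R$ therefore agree. By {\sc Thm.~A}(3), each $R$-brane then has a contractible space of extensions to a Floer theory. A $U$-brane lifts $\Omega\tP\to BO$ to a loop map into $BU$, and so gives a ring map $\A_0\to MU\to\tau_{\le N-3}MU$.
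\end{proof}

There is exactly one ring map $\A\to H\bb F_2$. Indeed, the Thom class provides one, and $\pi_0\A=\pi_0\A_0$ is additively generated by units, namely the classes of loops.

\subsection{Recovering Floer homology}\label{ssec:hf}
Let $\Bbbk=\bb F_2$, or $\Bbbk=\bb Z$ if coherent orientations are given. Write $H\succ H'$ if $\int\min_M(H_t-H'_t)\,dt>0$. Let $\cH^{\rm nd}$ be the poset of non-degenerate Hamiltonians, with an arrow $H\to H'$ when $H\succ H'$.

We use the standard monotone Floer complex ${\rm CF}(H)$ over $\Bbbk$, generated by capped chords \cite{Oh}, with its continuation maps and their higher homotopies, cf.~\cite{Var}. These involve only moduli spaces of dimension at most one, where $N\ge3$ excludes bubbles. A trajectory $v$ from $x$ to $y$ for a homotopy $H_s$ from $H$ to $H'$ satisfies
\begin{equation}\label{eq:energy}
\cS_H(x)-\cS_{H'}(y)={\rm Energy}(v)-\iint(\partial_sH_s)(v)\,ds\,dt.
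\end{equation}
The homotopies with $\int\max_M\partial_sH_s\,dt\le0$ form a convex set and do not raise the action. So the quotient complexes ${\rm CF}^{\ge0}(H)$ form a functor on $\cH^{\rm nd}$, and its restriction to a finite subposet can be computed from any regular choice of such data.

\begin{DEF}[Functorial lifts]\label{def:lift}
Let $R$ be a connective $\bb E_1$-ring spectrum with $\pi_0R=\Bbbk$. A \emph{functorial lift} is a functor $\Phi$ from $\cH^{\rm nd}$ to bounded below left $R$-modules, with a natural equivalence $H\Bbbk\otimes_R\Phi\simeq\Sigma^{-1}{\rm CF}^{\ge0}$.
\end{DEF}

\begin{THM}[Comparison]\label{thm:comp}
For every functorial lift $\Phi$ there is a ring map $\A\to R$ with
\[ \cofib\big(\Phi(H-s)\to\Phi(H-t)\big)\simeq R\otimes_\A X^{[s,t)}(H) \]
for all non-degenerate $H$ and all $s<t$, compatibly with continuation maps.
\end{THM}

This is {\sc Thm.~B}(3). Taking $R=H\bb F_2$ gives {\sc Thm.~B}(2). The idea of turning Floer complexes into a sheaf is due to Viterbo \cite{Vit}, and Step 2 below adapts the Mayer--Vietoris argument of Varolgunes \cite{Var}.

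\begin{proof}
\emph{Step 1: a sheaf.} Let $U_{H'}=\{H:H\prec H'\}$. On each finite-dimensional subspace $V\ni1$ of $\cH$, form the coend
\[ F=\int^{H'\in\cH^{\rm nd}}\Phi(H')\otimes\bb S_{U_{H'}\cap V}. \]
These sheaves are compatible with restriction, and $F_H=\colim_{H'\succ H}\Phi(H')$, a filtered colimit. The sets $U_{H'}$ are open, convex, and stable under subtracting elements of the cone $\gamma=\{K:\int\min_MK_t\,dt\ge0\}$. So $\ms(F)$ is non-negative on $\gamma$, and the maps of (S1) are induced by those of $\Phi$.

The functor $H\Bbbk\otimes_R-$ detects vanishing and freeness of rank one among bounded below modules. Hence $F_H\simeq\Phi(H)$ for non-degenerate $H$, and the jump of $F$ at $\lambda_0$ is free of rank one. By {\sc Thm.~A}(3), it remains to prove that $\ms(F)\subset\Lambda$.

\emph{Step 2: locality.} Fix $H_*\in V$. Let $K_1,\dots,K_l\in V$ be non-negative, and suppose that the graph of each chord of $H_*$ of action zero misses the support of some $K_i$. Put $K_0=1$. We claim that, for small $\delta>0$, the cube
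\begin{equation}\label{eq:cube}
\{0,1\}^{l+1}\ni\epsilon\longmapsto T_{\delta\sum_{i\ge0}\epsilon_iK_i}F
\end{equation}
has zero total cofiber near $H_*$.

Its stalk at $H$ is a sequential colimit of cubes of values of $\Phi$, so it suffices to treat the corresponding Floer complexes. After taking the cofiber in direction $0$, these cubes are
\[ \epsilon\longmapsto{\rm CF}^{[0,\delta)}\big(H^\epsilon-\beta\textstyle\sum_{i\ge1}\epsilon_i\big),\qquad H^\epsilon=H'-\delta\textstyle\sum_{i\ge1}\epsilon_iK_i. \]
Here $H'>H$ is close to $H$ and generic, so that each $H^\epsilon$ is non-degenerate and has no chord of action $0$ or $\delta$. The constant $\beta>0$ makes the cube strictly monotone, and may be taken as small as we like once $H'$ is fixed. The generators form a finite set, independent of $\beta$. If $\delta$ is small and $H$ is near $H_*$, each of them misses the support of some $K_i$.

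Use the homotopies obtained by letting each $\epsilon_i$ increase from $0$ to $1$, with regularizing perturbations that are small compared to $\beta$. Filter the total complex by the values $\cS_{H^\epsilon}(x)$. By \eqref{eq:energy}, the differential respects this filtration for small $\beta$, and trajectories that preserve the value have energy $O(\beta)$. By Gromov compactness, for small $\beta$ they are close to constant strips. So the associated graded splits into summands, one for each capped path $x$ and each value.

Given such a summand, choose $i$ such that $K_i$ vanishes near $x$. Changing $\epsilon_i$ then preserves its set of generators. Each edge map in direction $i$ counts a single solution, the perturbation of the constant strip at $x$, which is regular. These edge maps are isomorphisms, so the summand is acyclic. This proves the claim.

\emph{Step 3: no $\eta\in\ms(F)_{H_*}$ is positive on all of $K_0,\dots,K_l$.} Let $G$ be any sheaf with microsupport non-negative on $K$. On a thin slab transverse to $K$, the map $G\to T_{\delta K}G$ factors through the pull-back of $G$ from an intermediate hyperplane. This pull-back is constant in the direction $K$. So the map vanishes microlocally at covectors positive on $K$, and any such covector in $\ms(G)$ lies in the microsupport of the cofiber. Applying this $l+1$ times would put $\eta$ in the microsupport of the total cofiber of \eqref{eq:cube}, contradicting Step 2.

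\emph{Step 4: conclusion.} Let $\eta_V\in\ms(F|_V)_{H_*}$. Since $1$ is interior to $\gamma$, we may normalize so that $\eta_V(1)=1$. Restriction is non-characteristic, so for every larger $V'$ there is an extension $\eta_{V'}\in\ms(F|_{V'})_{H_*}$ of $\eta_V$. These satisfy $|\eta_{V'}(K)|\le\max|K|$. By Tychonoff's theorem they have a pointwise cluster point $\eta$, a linear functional on $\cH$ which is non-negative on $\gamma$. It is a probability measure on $[0,1]\times M$. Its marginal on $[0,1]$ is Lebesgue measure, because $\gamma$ contains all functions of $t$ with mean zero.

Suppose that $\eta$ is not supported on the graph of any chord of $H_*$ of action zero. For each such chord there is then a $K\ge0$ which vanishes near its graph and has $\eta(K)>0$. These chords form a compact set, so finitely many $K_i$ suffice. Some $V'$ contains them and has $\eta_{V'}(K_i)>0$ for all $i$, contrary to Step 3. Hence $\eta=\xi_x$ for a chord $x$ of action zero, and $(H_*,\eta_V)\in\Lambda$.
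\end{proof}

\subsection{Sharpness: projective spaces}\label{ssec:proj}
Let $L=\bb{RP}^n\subset\bb{CP}^n$ with $n\equiv3\pmod4$, and put $R=\tau_{\le n-1}MU=\tau_{\le N-2}MU$. The stable tangent bundle of $L$ is the restriction of $\frac{n+1}2\mathcal O(1)$, so $U$-branes exist \cite{Bon}.

The capped chords of $H=0$ form one copy of $L$ at each action level $ka$. By {\sc Prop.~\ref{prop:jump}}, an $R$-brane gives a local system $\nu_k$ of free $R$-modules of rank one on the $k$-th copy. After an overall shift, $\nu_k$ lies in degree $kN$. The pull-back of $\nu_0$ to $S^n$ is classified by an element
\[ e\in\pi_nBGL_1(R)=\pi_{n-1}MU. \]
Call the brane \emph{oriented} if $\pi_1L$ acts trivially on $\pi_0\nu_0\cong\bb Z$.

\begin{PROP}[A necessary condition]\label{prop:nec}
If an oriented $R$-brane on $L$ extends to a Floer theory, then $e=0$.
\end{PROP}

\begin{proof}
Let $F$ be the Floer theory. In each degree, the homotopy of $H\bb Q\otimes_RF^{[s,t)}(H)$ stabilizes as the window grows. Call the result $h_*$. It is independent of $H$, by {\sc Thm.~A}(2). The homology of $L$ with a rational local system of rank one is concentrated in degrees $0$ and $n$. Taking $H=0$, we see that $h_*$ is concentrated in degrees $0,-1$ modulo $N$.

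Next let $H$ generate the loop $[e^{2\pi it}z_0:z_1:\dots:z_n]$. Its chords again form a Morse--Bott copy of $L$. At $[1:0:\dots:0]$, the linearized flow makes one full turn in each of $n$ complex directions. So the indices are shifted by $\pm2n\equiv\mp2$ modulo $N$. Since $N\ge4$, the two sets of possible degrees are disjoint, and $h_*=0$.

Return to $H=0$. As the brane is oriented, level $0$ has a rational fundamental class in degree $n$. Lower levels lie in negative degrees, and the only class of degree $n+1$ is the point class of level $1$. Since $h_*=0$, the latter must kill the former. So the attaching map $\Sigma^{-1}C_*(L;\nu_1)\to C_*(L;\nu_0)$, restricted to a point, gives an element of $\pi_nC_*(L;\nu_0)$ of nonzero degree on the top cell. Rationally, the double cover gives
\[ C_*(L;\nu_0)\simeq C_*(S^n;\nu_0)\simeq\cofib(e:\Sigma^{n-1}R\to R). \]
Such an element exists only if $e$ is torsion, and $\pi_{n-1}MU$ is torsion-free.
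\end{proof}

\begin{proof}[Proof of {\sc Thm.~C}]
A $U$-brane can be changed by any map $P\to SO$. This tensors the associated $MU$-brane with the local system obtained from $SO\simeq B(O/U)\to BGL_1(MU)$. We use maps that factor through the evaluation $P\to L$ at time $0$. The generator of $\pi_1SO$ acts by $-1$. So, after using the reflection map $\bb{RP}^n\to SO$ if necessary, we may start from an oriented $U$-brane.

Let $\chi$ generate $\pi_nSO=\pi_{n-1}(O/U)\cong\bb Z$. Its image $\bar\chi\in\pi_{n-1}MU$ is the class of $S^{n-1}$ with the corresponding stable complex structure. Since $\pi_nBO=0$, the map $\pi_{n-1}(O/U)\to\pi_{n-1}BU$ is injective. So this sphere has a nonzero Chern number, and $\bar\chi\neq0$.

For $k\in\bb Z$, change the $U$-brane by $L\to S^n\xrightarrow{k\chi}SO$, where the first map has degree one. The brane stays oriented, and $e$ changes by $2k\bar\chi$. These branes are distinct, and by {\sc Prop.~\ref{prop:nec}} at most one of them extends to a Floer theory over $R$. Finally, if $w$ were zero, then $\tau_{\le N-2}\A_0\simeq\tau_{\le N-2}\A$, and all of them would extend.
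\end{proof}

\begin{RMK}[Further directions]
We leave the following questions open.
\begin{enumerate}
\item One expects $w$ to count the disks and spheres of area $a$, and $o_k$ those of area $ka$. This would confine the obstructions to classes coming from $M$, $L_0$ and $L_1$, rather than from all of $\tP$.
\item Rationality is what makes $\Lambda$ closed. For a dense period group, $\A$ should be replaced by a curved deformation of $\A_0$ over a Novikov ring.
\item Concatenation of Hamiltonians should relate the categories $\cC$ of different pairs of Lagrangians. This may lead to a spectral Fukaya category for closed symplectic manifolds.
\end{enumerate}
\end{RMK}

\end{document}
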